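\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{que}[thmintro]{Question}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}
\newcommand{\mh}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\begin{center}
\textbf{\Large Hochschild cohomology of affine Hecke algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

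\begin{minipage}{12cm}
\textbf{Abstract.}

We compute the Hochschild cohomology of every affine Hecke algebra with positive parameters, as a module over its centre. It is a sum of Hodge pieces of intersection complexes on the variety of central characters. The principal summand belongs to the square root of the Plancherel density. We determine the supports and ranks of all other summands from spin characters of finite groups, by proving an existence theorem for modules with a prescribed Dirac index. For $GL_n$ with $q \neq 1$ only the principal summand occurs.

The stalks of the same complexes count the self-dual irreducible modules. The decomposition and the counting formula hold for every Bernstein block of every reductive $p$-adic group, where the duality is that of Aubert and Zelevinsky.
\end{minipage}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

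Much is known about the Hochschild homology of Hecke algebras. Solleveld \cite{Sol2} described it for affine Hecke algebras by differential forms on an extended quotient, and later treated reductive $p$-adic groups \cite{Sol3}. For the cocentre at arbitrary parameters see \cite{CiHe,He}. In the introduction of \cite{Sol2} Solleveld raised the problem of computing
\[
HH^* (\mc H) = \Ext^*_{\mc H \otimes \mc H^{op}} (\mc H,\mc H) ,
\]
and pointed out that his results on homology do not reach it. These groups control the derivations and deformations of $\mc H$. For a block of representations of a $p$-adic group they form the derived version of the Bernstein centre. When all parameters equal 1, $\mc H$ is a crossed product and the answer is known \cite{GiKa,ShWi}. We know of no general computation in positive degrees for other parameters. In this paper we solve the problem for all positive parameters.

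Let $\mc H = \mc H (\mc R,q)$ have root system $R$, Weyl group $W$ and torus $T$ of dimension $n$. Its centre is $\mc O (X)$ with $X = T/W$. Let $\mu = \prod_{\alpha \in R} c_\alpha^{-1}$ be the Plancherel density of the principal series, and fix a nonzero rational function $\delta$ on $T$ with $w \delta = \det (w) \delta$ for $w \in W$. The \emph{reducibility divisor} is the union of the prime divisors of $X$ whose general point is the central character of more than one irreducible module. An irreducible module $U$ is \emph{self-dual} if $\Ext^n_{\mc H}(U,U) \neq 0$. For $p$-adic groups this means that $U$ is fixed by the Aubert--Zelevinsky involution.

Suppose that $S \subset X$ is closed and irreducible and that $\mc L$ is a local system with finite monodromy on a dense open subset of $S$. Saito's theory attaches to the intersection complex $IC (S,\mc L)$ finitely generated $\mc O (S)$-modules $IH^{a,b}(S,\mc L)$, which generalize the groups $H^b (S,\Omega^a)$ of a smooth variety.

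\begin{thmintro}\label{thmi:1}
(See Theorem \ref{thm:main} and Proposition \ref{prop:mu}.) \\
There are local systems $\mc L_S$ with finite monodromy, indexed by the irreducible closed subvarieties $S \subset X$ and almost all zero, with the following properties.
\enuma{
\item There are isomorphisms of $\mc O (X)$-modules
\[
HH^i (\mc H) \cong \bigoplus_S \bigoplus_{a - b = n - i} IH^{a,b}(S,\mc L_S) .
\]
\item The stalk of $\bigoplus_S IC (S,\mc L_S)$ at $x$ lives in even degrees. Its dimension is the number of self-dual irreducible modules with central character $x$.
\item $HH^i (\mc H)$ is the direct sum of a torsion module and the module of $i$-vector fields on $X$ that are logarithmic along the reducibility divisor. For $i \leq 1$ there is no torsion.
\item $\mc L_X$ is the rank one local system defined by $\sqrt{\mu} / \delta$.
}
Parts (a), (b) and (c) also hold for every Bernstein block of smooth complex representations of a connected reductive $p$-adic group.
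\end{thmintro}

We construct $\mc L_S$ from the self-dual modules over the generic point of $S$, by dividing out the radical of a twisted Euler--Poincar\'e form. The second theorem finds its rank without any knowledge of those modules. For a set $P$ of simple roots, write a point of $T_P$ in polar form as $u \exp (x)$, and let $G$ be the stabilizer of $u$ in $W(R_P)$. The Dirac theory of Barbasch, Ciubotaru and Trapa \cite{BCT} assigns a central character to each irreducible spin representation of the pin cover of $G$.

\begin{thmintro}\label{thmi:2}
(See Theorems \ref{thm:dirac} and \ref{thm:supports}.) \\
The local system $\mc L_S$ vanishes unless $S$ is the image of a coset $u \exp (x) T^P$ with $|P|$ even. For such $S$, consider the linear combinations of the irreducible spin characters with central character $x$. The rank of $\mc L_S$ is the dimension of the space of those combinations that are supported on the elliptic elements.
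\end{thmintro}

This rests on a Dirac induction theorem: every such class function is the Dirac index of a linear combination of self-dual modules. For the ordinary elliptic theory, Dirac induction is due to Ciubotaru, Opdam and Trapa \cite{COT}. There the elliptic space has a dimension that is known beforehand and independent of the parameters. Here the dimension jumps with the parameters, and we obtain the modules from a Lefschetz argument with perverse sheaves.

\begin{thmintro}\label{thmi:3}
(See Corollary \ref{cor:classical}.) \\
Let $\mc H$ be the affine Hecke algebra of $GL_n$ with parameter $q>0$, $q \neq 1$. Let $\mc L$ be the local system on $X = (\C^\times)^n / S_n$ defined by $\prod_{i \neq j} (t_i - q t_j)^{1/2}$. Then
\[
HH^i (\mc H) \cong \bigoplus_{a-b = n-i} IH^{a,b}(X,\mc L) ,
\]
and the number of self-dual irreducible modules with central character $x$ is the dimension of the stalk of $IC (X,\mc L)$ at $x$.
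\end{thmintro}

For the three-parameter algebra of type $\widetilde C_n$ we also list all summands. They are indexed by pairs of rectangular partitions.

Several ideas in the proofs come from elsewhere. We pass from cohomology to homology by Van den Bergh's duality \cite{VdB} and the canonical cover of Stafford and Van den Bergh \cite{SVdB} (see also \cite{InYa}). We decompose the diagonal bimodule in the manner of Bloch and Srinivas \cite{BlSr}, in a noncommutative version of the relative correspondences of \cite{CoHa}. Euler forms play the role that intersection forms have in \cite{dCM}. The periodic cyclic homology of algebras that are finite over their centre was studied in \cite{KNS}, and intersection cohomology was related to certain noncommutative resolutions in \cite{Pad}.

Our isomorphisms involve choices, and they describe only the module structure over the centre. The following remains open.

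\begin{que}
What are the cup product and the Gerstenhaber bracket in terms of Theorem \ref{thmi:1}.a?
\end{que}

Section 1 collects the published results that we use. In Section 2 we study families of representations over smooth varieties, and prove the auxiliary statements about Hochschild and periodic cyclic homology. Section 3 contains the computation of Hochschild cohomology: first the general formula, then graded Hecke algebras, and finally affine Hecke algebras.

\section{Preliminaries}

\subsection{Affine and graded Hecke algebras}

We use the conventions of \cite[\S 1]{Sol2}, except that $X$ and $Y$ will be varieties. The parameter function $q$ is positive throughout. The algebra $\mc H = \mc H (\mc R,q)$ is free of rank $|W|$ over its subalgebra $\mc O (T)$, its centre is $\mc O (T)^W$, and over the fraction field of the centre it becomes $\C (T) \rtimes W$ \cite{Lus}. Its global dimension is $n = \dim T$ \cite{OpSo}. Let $q_\alpha$ and $q'_\alpha$ be the parameters attached to the conjugacy classes of the reflections $s_\alpha$ and $t_\alpha s_\alpha$. Regarding $\alpha$ as a function on $T$, we have
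\begin{equation}\label{eq:c}
c_\alpha = \frac{\big( \alpha + (q'_\alpha / q_\alpha)^{1/2} \big) \big( \alpha - (q_\alpha q'_\alpha)^{-1/2} \big)}{(\alpha + 1)(\alpha - 1)} .
\end{equation}
The poles of $c_\alpha$ lie in $T^{s_\alpha}$. Kato's criterion \cite{Kat} says that the principal series at $t \in T$ is irreducible if and only if no $c_\alpha$ vanishes at $t$ and $W_t$ is generated by the $s_\alpha$ for which $c_\alpha$ has a pole at $t$.

A set $P$ of simple roots determines a root system $R_P$, subtori $T_P$ and $T^P$, and affine Hecke algebras $\mc H_P$ and $\mc H^P$ with root system $R_P$ and tori $T_P$ and $T$. Here $T^P$ is the identity component of the common kernel of $P$. It acts on $\mc H^P$ by automorphisms that cover the translations. The pull-back of $\mc H^P$ along the \'etale cover $T_P / W(R_P) \times T^P \to T / W(R_P)$ is $\mc H_P \otimes \mc O (T^P)$.

Let $\mf t$ be the complexification of a Euclidean space of dimension $n$, with a root system $R$ in its dual (which need not span). Let $G = W \rtimes \Gamma$ be a finite group of orthogonal transformations, where $\Gamma$ preserves the simple roots, and let $k : R \to \C$ be $G$-invariant. The (extended) graded Hecke algebra $\mh H = \mc O (\mf t) \otimes \C [G]$ is defined by
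\[
v s_\alpha - s_\alpha \, s_\alpha (v) = k_\alpha \langle v ,\alpha^\vee \rangle , \qquad g v g^{-1} = g(v) \qquad (v \in \mf t^*,\ \alpha \text{ simple},\ g \in \Gamma) .
\]
Its centre is $\mc O (\mf t)^G$. The elements $\tilde v = v - \frac12 \sum_{\alpha > 0} k_\alpha \langle v,\alpha^\vee \rangle s_\alpha$ give Drinfeld's presentation: $g \tilde v g^{-1} = \widetilde{g v}$ for all $g \in G$, and $[\tilde v,\tilde v']$ is a linear combination of products of two reflections. Therefore
\[
\sigma (\tilde v) = \tilde v , \qquad \sigma (g) = \det (g) g
\]
defines an involution of $\mh H$. The bimodule $\mh H$ has a projective Koszul resolution
\begin{equation}\label{eq:koszul}
\mh H \otimes_{\C [G]} (\Lambda^j \mf t^* \otimes \mh H), \qquad 0 \leq j \leq n ,
\end{equation}
whose differential removes one factor $v$ of a wedge product and inserts $\tilde v \otimes 1 - 1 \otimes \tilde v$. See \cite{Cha} for $\Gamma = 1$; the general case follows because that resolution is $\Gamma$-equivariant.

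\begin{thm}\label{thm:red}
\textup{(Lusztig's reduction theorems, \cite[\S 8--9]{Lus}, \cite[\S 4.1]{Opd}, \cite[\S 2.1]{Sol1})}
\enuma{
\item Let $t \in T$ satisfy $W_t \subset W(R_P)$. Suppose that for $\alpha \notin R_P$ no positive power of $\alpha (t)$ lies in the group generated by the parameters. Then the formal completions of $\mc H$ and $\mc H^P$ at the central characters defined by $t$ are Morita equivalent.
\item Let $t = u \exp (x)$ with $u$ unitary and $x$ real. Let $\mh H_u$ be the graded Hecke algebra on $\mr{Lie}(T)$ with group $W_u$, root system $\{ \alpha \mid s_\alpha u = u \}$ and parameters $k_\alpha = \frac12 (\log q_\alpha + \alpha (u) \log q'_\alpha)$. Then the completions of $\mc H$ at $Wt$ and of $\mh H_u$ at $W_u x$ are Morita equivalent.
}
Both equivalences induce the evident isomorphisms of completed centres.
\end{thm}

\subsection{The Dirac operator}

Suppose that $n = \dim \mf t$ is even. Let $\mh S$ be the irreducible module of the Clifford algebra of $\mf t^*$, with relations $v^2 = - |v|^2$, and let $\gamma$ be its grading operator. Let $\widetilde G$ be the preimage of $G$ in the pin group. A \emph{spin} representation of $\widetilde G$ is one on which the kernel of $\widetilde G \to G$ acts by its nontrivial character. An element $g$ is \emph{elliptic} if $\det (1-g) \neq 0$. We have
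\begin{equation}\label{eq:spin}
| \tr (g \gamma, \mh S) |^2 = \det (1-g) , \qquad | \tr (g,\mh S) |^2 = \det (1+g) .
\end{equation}
For an orthonormal basis $(v_i)$ put $\Omega = \sum_i v_i^2 \in \mc O (\mf t)^G$. For every $\mh H$-module $U$ the operator $\mc D = \sum_i \tilde v_i \otimes v_i \gamma$ acts on $U \otimes \mh S$. It is the usual Dirac operator multiplied by $\gamma$. This factor does not change its kernel or image, and makes it commute with $\widetilde G$.

\begin{thm}\label{thm:BCT}
\textup{\cite{BCT,Ciu}}
To every irreducible spin representation $\rho$ one can attach a point $x(\rho) \in \mf t / G$, homogeneous of degree one in $k$, such that:
\enuma{
\item $\mc D^2 = \Omega - \Omega (x(\rho))$ on the $\rho$-isotypic part of $U \otimes \mh S$;
\item if $U$ is irreducible and $\rho$ occurs in $\ker \mc D / (\ker \mc D \cap \mr{im}\, \mc D)$, then $U$ has central character $x(\rho)$.
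}
\end{thm}

We write $\mr{Sp}_x (\mh H)$ for the space of linear combinations of the characters $\chi_\rho$ with $x(\rho) = x$ that vanish on all non-elliptic elements of $\widetilde G$.

\subsection{Homologically homogeneous algebras}\label{sec:homhom}

Let $A$ be an algebra that is finitely generated as a module over its centre $\mc O (X)$, where $X$ is an irreducible affine variety of dimension $n$. It is \emph{homologically homogeneous} if all simple modules have projective dimension $n$. We need the following facts from \cite{SVdB}.
\begin{itemize}
\item Such an $A$ is prime, it has global dimension $n$, and $X$ is normal with rational singularities. Conversely, a prime algebra of global dimension $n$ that is Cohen--Macaulay over $\mc O (X)$ is homologically homogeneous.
\item At a prime divisor $F \subset X$ the order $A$ is hereditary. Over the strict henselization it is thus a block triangular order, say with $e_F$ simple modules. Its radical $\mf r_F$ is invertible and permutes these cyclically, and $\mf r_F^{e_F}$ is generated by a uniformizer.
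\item The bimodule $\omega = \Hom_{\mc O (X)}(A,\omega_X)$ is invertible. It is isomorphic to the reflexive fractional ideal that equals $\mf r_F^{1-e_F} \otimes \omega_X$ at each $F$.
\item $A^e = A \otimes A^{op}$ has finite global dimension and $R\Hom_{A^e}(A,A^e) \cong \omega^{-1}[-n]$.
\end{itemize}
The last point gives Van den Bergh's duality \cite{VdB}, natural in the bimodule $M$:
\begin{equation}\label{eq:VdB}
H^i (A,M) \cong H_{n-i}(A, \omega^{-1} \otimes_A M) .
\end{equation}
Taking $M = \mr{End}_\C (U)$ we see that a simple module $U$ has $\Ext^n_A (U,U) \neq 0$ if and only if $\omega \otimes_A U \cong U$. Then we call $U$ \emph{self-dual}.

Put $D = \sum_F (1 - 1/e_F) F$. Its support is the reducibility divisor. We will always assume that
\begin{equation}\label{eq:tors}
\mr{div}(z) = - N (K_X + D) \quad \text{for some } z \in \C (X)^\times \text{ and some } N \geq 1.
\end{equation}
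This says that $\omega^N = z A$ as fractional ideals. It holds whenever $X$ is the quotient of a torus or a vector space by a finite group, since the class group of $X$ is then torsion.

The algebras $\mc H$ and $\mh H$ satisfy all these conditions. So do Bernstein blocks. Such a block is the module category of an algebra that is finite over the ring of functions on a finite quotient of a torus \cite{Ber}. Its irreducible objects have projective dimension equal to the dimension of that torus, and $\omega$ acts on them by the Aubert--Zelevinsky involution \cite{ScSt,BBK,NoPr}.

\subsection{Hodge modules}\label{sec:hodge}

Let $X$ be a smooth quasi-projective variety. We use Saito's category $D^b MHM(X)$ \cite{Sai1,Sai2}. Let $\mc P$ be the category whose objects are the pure complexes of weight zero, with
\[
\mc P (M,M') = \bigoplus\nolimits_{j \in \Z} \Hom (M, M'(j)[2j]) .
\]
The rule $\gr M = \bigoplus_k H^k (M)(\lfloor k/2 \rfloor)$ defines a functor from $\mc P$ to the semisimple category of sums of pure Hodge modules of weights 0 and 1. Decomposition by strict support gives $\gr = \bigoplus_S \gr_S$.

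\begin{lem}\label{lem:P}
The functor $\gr$ is full and reflects isomorphisms. Idempotents split in $\mc P$.
\end{lem}
\emph{Proof.}
A pure complex is the sum of its shifted cohomology objects. Hence every object of $\mc P$ is isomorphic to $N_0 \oplus N_1[-1]$, with $N_i$ a Hodge module of weight $i$. Morphisms between such objects are sums of Ext classes, and $\gr$ extracts the part of degree zero. Thus $\gr$ is full and essentially surjective. The degrees that occur are bounded, so the kernel of $\gr$ on an endomorphism ring is nilpotent. Finally, units lift modulo a nilpotent ideal, and idempotents that are congruent modulo such an ideal are conjugate. $\qquad \Box$
\\[2mm]

Write $\mr{Gr}^a = \gr^F_{-a} DR : D^b MHM (X) \to D^b_{coh}(X)$. When $X$ is affine,
\[
\mathbf H_i (M) = \bigoplus\nolimits_a H^{2a-i}(X, \mr{Gr}^a M)
\]
is a functor from $\mc P$ to $\mc O (X)$-modules. For $Y$ smooth and $f : Y \to X$ projective, $f_* \Q_Y$ belongs to $\mc P$ and $\mr{Gr}^a f_* \Q_Y \cong Rf_* \Omega^a_Y [-a]$. Hence
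\begin{equation}\label{eq:HY}
\mathbf H_i (f_* \Q_Y) \cong \bigoplus\nolimits_{a-b=i} H^b (Y,\Omega_Y^a) .
\end{equation}
This identification respects pull-backs and first Chern classes \cite{Sai1,Sai3}.

Let $S \subset X$ be closed and irreducible. A finite dimensional continuous representation $\mc L$ of the absolute Galois group of $\C (S)$ is the same thing as a local system with finite monodromy on some dense open subset of $S$. If $\mc L$ is defined over $\Q$, we give it Hodge type $(0,0)$ and let $IC (S,\mc L) \in \mc P$ be its intersection complex, normalized so that generically it is $\mc L$ in degree zero. For $X$ affine we put
\[
IH^{a,b}(S,\mc L) = H^{a+b} \big( X, \mr{Gr}^a IC (S,\mc L) \big) .
\]
This is an $\mc O (S)$-module, independent of the embedding $S \subset X$. Being a $\Q$-linear functor of $\mc L$ with values in complex vector spaces, it extends to complex $\mc L$ by taking images of idempotents.

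Let $\mc L$ be the permutation representation of a finite cover of $S$ and let $Y$ be a resolution of that cover. By the decomposition theorem, $IH^{a,b}(S,\mc L)$ is a summand of $H^b (Y,\Omega^a)$ whose complement is a torsion $\mc O (S)$-module. In particular $IH^{a,0}(S,\mc L) = H^0 (Y,\Omega^a)$. For every $\mc L$ it follows that $IH^{a,b}$ is torsion if $b>0$ and zero if $b<0$. The de Rham complex of a Hodge module lives in degrees $\leq 0$, so
\begin{equation}\label{eq:range}
IH^{a,b}(S,\mc L) = 0 \quad \text{if } a + b > \dim S .
\end{equation}
Cohomology of constructible complexes will always have complex coefficients.

\section{Algebraic families of representations}

In this section $X$ is smooth and quasi-projective. A \emph{regular $X$-algebra} is a coherent sheaf of $\mc O_X$-algebras that has finite global dimension over every affine open subset. We do not require that $\mc O_X$ acts faithfully. An algebra with a singular centre can therefore be treated by embedding the spectrum of the centre in an affine space.

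\subsection{Correspondences}

We define a $\Q$-linear category $\mc K$. Its objects are the regular $X$-algebras and the smooth, possibly disconnected, varieties that are projective over $X$. The varieties form a full subcategory $\mc K^{sm}$. Every object $a$ has a dg category $D(a)$ of bounded complexes of coherent modules. These complexes are perfect, and $D(a)$ is linear over the perfect complexes on $X$.

A \emph{kernel} from $a$ to $b$ is a complex of modules over the derived product $b \otimes^L_{\mc O_X} a^{op}$ with bounded coherent cohomology. It defines an $X$-linear dg functor $D(a) \to D(b)$, and composition of functors is convolution of kernels; compare \cite{BFN}. Convolution preserves coherence because all objects are proper over $X$, and boundedness because they are regular. We let $\mc K (a,b)$ be the Grothendieck group of kernels, tensored with $\Q$. Taking cohomology identifies it with the rational Grothendieck group of coherent modules over the underived product. For instance
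\[
\mc K (Y,Y') = G_0 (Y \times_X Y')_\Q , \qquad \mc K (A,A) = G_0 (A \otimes_{\mc O_X} A^{op})_\Q .
\]
A coherent sheaf $\mc U$ on $Y$ with a left $A$-action over $\mc O_X$ is a family of representations of $A$, and it gives a morphism $Y \to A$. A family $\mc V$ of right modules gives a morphism $A \to Y$. The composite $A \to Y \to A$ is the class of $Rf_* (\mc U \otimes^L \mc V)$, where $f : Y \to X$.

\begin{prop}\label{prop:diag}
Every regular $X$-algebra $A$ is a retract in $\mc K$ of an object of $\mc K^{sm}$.
\end{prop}
\emph{Proof.}
Put $C = A \otimes_{\mc O_X} A^{op}$. We claim that the classes $Rf_* (\mc U \otimes^L \mc V)$ span $G_0 (C)_\Q$. Use induction on the dimension of the support and the localization sequence for $G_0$. It is then enough to do the following. Given an irreducible closed $S \subset X$ with function field $K$ and a simple $C \otimes K$-module $Q$, we must find such a class that is supported on $S$ and is generically a nonzero multiple of $Q$.

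Choose a finite extension $L/K$ over which all simple modules of $A \otimes L$ are absolutely simple. Then $Q \otimes_K L$ contains a module $U \otimes_L V$, with $U$ a simple left and $V$ a simple right $A \otimes L$-module. As a $C \otimes K$-module, $U \otimes_L V$ embeds in $Q^{[L:K]}$, so it is a multiple of $Q$. Let $Y$ be a projective resolution of the normalization of $S$ in $L$. Let $\mc U$ and $\mc V$ be the subsheaves of the constant sheaves $U$ and $V$ that are generated over $f^* A$ by bases. They have the required property.

Now write $\mr{id}_A$ as a linear combination of composites $A \to Y_j \to A$. Then $A$ is a retract of $\bigsqcup_j Y_j$. $\qquad \Box$
\\[2mm]

Consequently a functor from $\mc K^{sm}$ to an idempotent complete category extends to $\mc K$. Likewise, a natural transformation between the restrictions of two functors to $\mc K^{sm}$ extends uniquely to $\mc K$.

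A map $g$ of varieties over $X$ gives morphisms $g^*$ and $g_*$ in $\mc K^{sm}$, and $K_0 (Y)$ acts on $Y$ by multiplication. By resolving the subvarieties of $Y \times_X Y'$, one sees that every morphism is a linear combination of morphisms $h_* g^*$. The next lemma is a formal Riemann--Roch theorem in the style of \cite{Pan}. It does not assume homotopy invariance, which fails for Hochschild homology.

\begin{lem}\label{lem:rigid}
Let $F,F'$ be $\Q$-linear functors from $\mc K^{sm}$ to vector spaces. Let $\phi_Y : F(Y) \to F'(Y)$ be linear maps that commute with all pull-backs and with multiplication by line bundles. Then $\phi$ is a natural transformation.
\end{lem}
\emph{Proof.}
Pull-back to a flag bundle is split injective, so $\phi$ commutes with multiplication by all of $K_0 (Y)$. It remains to treat $g_*$, where $g$ is a projective bundle or a closed immersion. We use Orlov's decompositions for projective bundles and blow-ups \cite{Orl}. They are given by kernels over $X$, so they yield direct sum decompositions in $\mc K^{sm}$.

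Let $p : E \to Y$ be a $\mh P^m$-bundle and $\eta = 1 - [\mc O (1)]$. Each element of $F(E)$ or $F'(E)$ is uniquely of the form $\sum_{l=0}^m \eta^l p^* a_l$. Since $p_* (\eta^l p^* a) = p_* (\eta^l) a$, the map $\phi$ commutes with $p_*$.

Let $i : Z \to Y$ be a closed immersion of connected varieties, of codimension $m \geq 1$. Let $\pi : \hat Y \to Y \times \mh P^1$ be the blow-up of $Z \times \{0\}$. Its fibre over $0$ is the union of the exceptional divisor $j : E \to \hat Y$ and of $j' : \mr{Bl}_Z Y \to \hat Y$. Here $p : E \to Z$ is a $\mh P^m$-bundle. Let $j_\infty : Y \to \hat Y$ be the fibre over $\infty$. Let $\kappa \in \mc K (Z,\hat Y)$ be pull-back to $Z \times \mh P^1$ followed by push-forward along its strict transform. This transform is disjoint from $\mr{Bl}_Z Y$ and meets $E$ transversally in a section $s(Z)$. Hence
\[
j_\infty^* \kappa = i_* , \qquad j'^* \kappa = 0 , \qquad j^* \kappa = [\mc O_{s(Z)}] \cdot p^* .
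\]
For $a \in F(Z)$, the element $c = \phi \kappa a - \kappa \phi a$ is therefore killed by $j^*$ and $j'^*$. We must show that $j_\infty^* c = 0$. Write
\[
c = \pi^* c_0 + j_* \sum\nolimits_{l=0}^{m-1} \eta^l p^* a_l .
\]
The morphism $j^* j_*$ is multiplication by $\eta$, and $j^* \pi^* c_0$ lies in the image of $p^*$. So $j^* c = 0$ forces all $a_l$ to vanish. Pull-back to $\mr{Bl}_Z Y$ is injective, so $j'^* c = 0$ shows that $c_0$ restricts to zero on $Y \times \{0\}$. Restriction to $Y \times \{0\}$ and restriction to $Y \times \{\infty\}$ are the same morphism in $\mc K$, because two points have the same class in $K_0 (\mh P^1)$. Thus $j_\infty^* c = 0$. $\qquad \Box$

\subsection{Realizations}

Let $\tau$ be the Riemann--Roch transformation \cite[Chapter 18]{Ful}. The maps
\[
G_0 (Y \times_X Y')_\Q \to CH_* (Y \times_X Y')_\Q , \qquad \alpha \mapsto \mr{td}(Y')^{-1} \tau (\alpha)
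\]
carry convolution to the composition of relative correspondences of \cite{CoHa}. By \cite{Jin} these correspondences are the morphisms between the motives $f_* \mathbf 1_Y (j)[2j]$ over $X$. By \cite{Tub} there is a realization of motives in $D^b MHM (X)$ that commutes with the six operations. Together these give a functor
\[
\mc M : \mc K^{sm} \to \mc P , \qquad \mc M (Y) = f_* \Q_Y .
\]
It sends $g^*$ to pull-back and multiplication by $\alpha$ to multiplication by $\mr{ch}(\alpha)$. It sends $g_*$ to the Gysin map, composed on both sides with invertible Todd classes. By Lemma \ref{lem:P} and Proposition \ref{prop:diag} it extends to $\mc K$. It commutes with restriction to open subsets of $X$.

For $Z \subset X$ locally closed we write $A|_Z = A \otimes_{\mc O_X} \mc O_Z$. For $Z$ closed, $G_0^Z (a)$ denotes the complexified Grothendieck group of the objects of $D(a)$ that are supported over $Z$.

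\begin{prop}\label{prop:real}
Let $A$ be a regular $X$-algebra. The following maps exist and are natural with respect to $\mc K$.
\enuma{
\item For $X$ affine, an isomorphism of $\mc O (X)$-modules $HH_i (A) \cong \mathbf H_i (\mc M (A))$.
\item For $Z$ locally closed, a $\Z / 2$-graded isomorphism $HP_* (A|_Z) \cong H^* (Z,\mc M (A))$.
\item For $Z$ closed, a map $\cl_Z : G_0^Z (A) \to H^*_Z (X,\mc M (A))$, compatible with enlarging $Z$ and with restriction to open subsets. Under (b), the restriction of $\cl_X (\alpha)$ to a locally closed $Z'$ is the Chern character of $A|_{Z'} \otimes^L_A \alpha$.
}
\end{prop}
\emph{Proof.}
Hochschild and periodic cyclic homology are additive on exact triangles of dg functors \cite{Kel}. Hence $a \mapsto HH_i (D(a))$ and $a \mapsto HP_* (D(a) \otimes_X Z)$ are functors on $\mc K$, where $\otimes_X Z$ denotes base change of dg categories. The first has values in $\mc O (X)$-modules.

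(a) The Hochschild--Kostant--Rosenberg isomorphism identifies $HH_i (Y)$ with the right hand side of \eqref{eq:HY}. It respects pull-backs and products, and the class of a line bundle is $\exp (c_1)$ \cite{Wei}. (Different normalizations of $c_1$ are reconciled by rescaling $\Omega^a$ by the $a$-th power of a constant.) By Lemma \ref{lem:rigid} we obtain an isomorphism of functors on $\mc K^{sm}$, and hence on $\mc K$.

(b) Periodic cyclic homology satisfies Zariski descent, and for a connective dg algebra it depends only on $H_0$ modulo nilpotent ideals \cite{Goo}. So the second functor sends $A$ to $HP_* (A|_Z)$ and $Y$ to $HP_* (f^{-1} Z)$. By \cite{FeTs,Wei} the latter is $H^* (f^{-1}Z,\C) = H^* (Z,\mc M (Y))$, compatibly with pull-backs and with multiplication by Chern characters. Apply Lemma \ref{lem:rigid} again.

(c) On $\mc K^{sm}$ take the localized Chern character with values in $H^*_{f^{-1}Z}(Y)$. It commutes with $g^*$, and with $g_*$ by Riemann--Roch with supports. So it extends to $\mc K$. The compatibilities are equalities of natural transformations that hold on $\mc K^{sm}$. $\qquad \Box$

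\subsection{Euler forms}

Let $S \subset X$ be closed and irreducible, with function field $K$. Let $A_S$ be the base change of $A$ to the strict henselization of $X$ at the generic point of $S$. It has finite global dimension, and its simple modules are those of $A \otimes \overline K$. Let $\mc R_S (A)$ be the $\Q$-vector space with these simple modules as a basis. It carries an action of $\mr{Gal}(\overline K / K)$ and an invariant bilinear form
\[
\chi_S (U,U') = \sum\nolimits_i (-1)^i \dim_{\overline K} \Ext^i_{A_S}(U,U') .
\]
We put $\mc E_S (A) = \mc R_S (A) / \{ u \mid \chi_S (u,-) = 0 \}$.

\begin{lem}\label{lem:vanish}
Let $h$ be a function on $X$ that vanishes on $S$ and is not a zero divisor in $A_S$. If $A_S / h$ has finite global dimension, then $\mc E_S (A) = 0$.
\end{lem}
\emph{Proof.}
By adjunction, $\chi_S (U,U')$ is the Euler form over $A_S/h$ of $A_S / h \otimes^L_{A_S} U$ and $U'$. The first of these has cohomology $U$ in two consecutive degrees, so its class is zero. $\qquad \Box$

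\begin{thm}\label{thm:dec}
For every regular $X$-algebra $A$, almost all $\mc E_S (A)$ are zero and
\[
\mc M (A) \cong \bigoplus\nolimits_S IC (S,\mc E_S (A)) \quad \text{in } \mc P .
\]
The isomorphism can be chosen equivariant for a given finite group of $\mc O_X$-algebra automorphisms of $A$.
\end{thm}
\emph{Proof.}
It suffices to identify $\gr_S$ of both sides equivariantly, for each $S$. Indeed, by Lemma \ref{lem:P} we can then lift to an isomorphism in $\mc P$ and average it over the group. A Hodge module with strict support $S$ is determined by its restriction to any open set that meets $S$, so we may shrink $X$.

Write $A$ as a retract of $f : Y \to X$. Let $g : Y' \to Y$ be the disjoint union of resolutions of the components of $f^{-1}(S)$. Choose a finite Galois extension $L/K$ such that the simple $A \otimes L$-modules $U_1,\dots,U_m$ are absolutely simple, and let $\tilde S$ be the normalization of $S$ in $L$. After shrinking we may assume:
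\begin{itemize}
\item $X$ is affine, $S$ is smooth of dimension $d$, and $Y' \to S$ is smooth;
\item $\tilde S \to S$ is \'etale and $\mc O (\tilde S)$ is free over $\mc O (S)$;
\item each $U_j$ extends to a free $\mc O (\tilde S)$-module $\mc U_j$ with an $A$-action;
\item $A \otimes_{\mc O (X)} \mc O (\tilde S) \to \prod_j \mr{End}(\mc U_j)$ is surjective with nilpotent kernel.
\end{itemize}
The $\mc U_j$ form a family $\mc U$ on the disjoint union $\Sigma$ of $m$ copies of $\tilde S$. This family and its dual define morphisms $\Phi : \Sigma \to A$ and $\Psi : A \to \Sigma$.

\emph{Step 1. Every morphism $Y' \to A$ factors through $\Phi$, and every morphism $A \to Y'$ factors through $\Psi$.}

Let $\mc F$ be a family of $A$-modules on $Y'$. Then $\mc F^{[L:K]} \cong \mc F \otimes_{\mc O (S)} \mc O (\tilde S)$. Filter the right hand side by the powers of the above nilpotent kernel. By Morita equivalence each subquotient has the form $\mc U \otimes_{\mc O_\Sigma} \mc F'$, with $\mc F'$ coherent on $Y' \times_S \Sigma$. Its class is $\Phi \circ [\mc F']$. Right modules are treated in the same way.

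\emph{Step 2. The map $\gr_S \mc M (g^*)$ is injective and $\gr_S \mc M (g_*)$ is surjective.}

Let $Q$ be the summand of $H^k (f_* \Q_Y)$ with strict support $S$. Shrink $X$ so that $Q$ is a variation of Hodge structure on $S$. Its weight is $k-d$. Choose a splitting $Q[-k] \to f_* \Q_Y$. At a point $x \in S$, the map induced by $g^*$ on $Q$ is the composite
\[
Q_x \hookrightarrow H^{k-d}(Y_x) \to H^{k-d}(Y'_x) .
\]
Since $Y'_x$ is smooth and projective and maps onto $Y_x$, the second arrow has kernel $W_{k-d-1}$ \cite[Proposition 8.2.5]{Del}. As $Q_x$ is pure of weight $k-d$, the composite is injective. The statement about $g_*$ follows by Verdier duality.

\emph{Step 3.} The composite $A \to Y \to Y'$ is injective on $\gr_S$, so by Step 1 $\gr_S \mc M (\Psi)$ is injective. Likewise $\gr_S \mc M (\Phi)$ is surjective. Hence $\gr_S \mc M (A)$ is the quotient of $\gr_S \mc M (\Sigma)$ by the kernel of $\Psi \Phi$.

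The Hodge module $\gr_S \mc M (\Sigma)$ corresponds to the permutation representation on the geometric generic fibre of $\Sigma \to S$. A point $s$ of this fibre gives a simple $A_S$-module $\mc U_s$, and every simple module arises in this way. The morphism $\Psi \Phi$ is the class of $\mc U^\vee \otimes^L_A \mc U$ on $\Sigma \times_S \Sigma$, and it acts on $\gr_S$ by the matrix of its generic ranks. By flat base change, the rank at $(s,s')$ is
\[
\sum\nolimits_i (-1)^i \dim \mr{Tor}_i^{A_S} (\mc U_{s'}^*, \mc U_s) = \chi_S (\mc U_s, \mc U_{s'}) .
\]
The quotient by the kernel of this matrix is $\mc E_S (A)$.

Finally, an automorphism of $A$ permutes the $U_j$. After shrinking, $\Phi$ intertwines it with the corresponding permutation of the copies of $\tilde S$. This gives the equivariance. $\qquad \Box$

\section{Hochschild cohomology}

\subsection{Homologically homogeneous algebras}

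Let $A$ be homologically homogeneous with centre $\mc O (X)$ of dimension $n$, and fix $z$ and $N$ as in \eqref{eq:tors}. Following \cite[\S 3]{SVdB} we form the canonical cover
\[
B = \bigoplus\nolimits_{j=0}^{N-1} \omega^{-j} \theta^j \; \subset \; (A \otimes \C (X))[\theta] / (\theta^N - z) .
\]
It is strongly graded by $\Z / N$, with $B_0 = A$ and $B_1 \cong \omega^{-1}$. Hence it has finite global dimension. After embedding $X$ in an affine space we can apply Section 2 to it.

An $N$-th root of unity $\zeta$ acts on $B$ by $\theta \mapsto \zeta \theta$. We indicate by a superscript $(1)$ the subspace on which every $\zeta$ acts as multiplication by $\zeta$, and we define
\[
\mc L_S = \mc L_S (A) = (\mc E_S (B) \otimes \C)^{(1)} .
\]
Generically $B$ is an Azumaya algebra over the cover $\theta^N = z$. So $\mc E_X (B)$ is the permutation representation of this cover, and $\mc L_X$ is the rank one summand belonging to $\theta$.

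\begin{thm}\label{thm:main}
\enuma{
\item As $\mc O (X)$-modules,
\[
HH^i (A) \cong \bigoplus_S \bigoplus_{a-b = n-i} IH^{a,b}(S,\mc L_S).
\]
\item The stalk of $\bigoplus_S IC (S,\mc L_S)$ at $x$ lives in even degrees, and its dimension is the number of self-dual simple $A$-modules with central character $x$.
\item Let $\mf X^i$ be the module of sections of $\Lambda^i T_X (- \log D)$ over the open set where $X$ and the support of $D$ are smooth. Then $HH^i (A)$ is isomorphic to the direct sum of $\mf X^i$ and a torsion module, which is zero for $i \leq 1$.
}
\end{thm}
\emph{Proof.}
(a) Let $\mc C$ be the linear category with objects $\Z / N$ and $\Hom (j,j') = B_{j'-j}$. Let $g$ be its automorphism that shifts the objects by one. The part of degree $1 \in \Z / N$ of the Hochschild complex of $B$ is the complex of $g$-coinvariants of the $g$-twisted Hochschild complex of $\mc C$. On this twisted complex Connes' operator is a homotopy between $g$ and the identity \cite{GeJo}. As $g$ has finite order, taking coinvariants does not change the homology. Since $B_1$ is invertible, $\mc C$ is Morita equivalent to $A$, and the twist corresponds to the bimodule $B_1$. Together with \eqref{eq:VdB} this gives $\mc O (X)$-linear isomorphisms
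\[
HH^i (A) \cong H_{n-i}(A,\omega^{-1}) \cong HH_{n-i}(B)^{(1)} .
\]
Now apply Proposition \ref{prop:real}.a and Theorem \ref{thm:dec}.

(b) By Proposition \ref{prop:real}.b the stalk is $HP_* (B|_x)^{(1)}$. The space $HP_* (B|_x)$ is even and has a basis indexed by the simple $B|_x$-modules, which the roots of unity permute. So the dimension in question is the number of free orbits. By Clifford theory for cyclic groups, the free orbits are precisely the sets of extensions to $B$ of the self-dual simple $A$-modules.

(c) The statement does not involve $N$, so we take $N$ minimal. Then $B$ is homologically homogeneous \cite[Proposition 3.1]{SVdB}. The spectrum $\tilde X$ of its centre is the normalization of $X$ in $\C (X)(\theta)$, and it has rational singularities. By \cite{KeSc} every form on the smooth locus of $\tilde X$ extends to a resolution. Hence $IH^{n-i,0}(X,\mc L_X)$ is the $(1)$-part of the module of $(n-i)$-forms on that smooth locus.

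Let $\nu$ be a rational $n$-form on $X$ with divisor $K_X$. By \eqref{eq:tors} the cover $\tilde X \to X$ has ramification index $e_F$ along $F$, and $\theta \nu$ has neither zeros nor poles on $\tilde X$. Contraction with $\theta \nu$ identifies the above module with the invariant $i$-vector fields on the smooth locus of $\tilde X$. For a cyclic cover branched along a smooth divisor, the invariant polyvector fields are the logarithmic ones on the base. So this module is $\mf X^i$.

All other summands in (a) are torsion. By \eqref{eq:range} a nonzero summand has $i \geq \mr{codim}\, S + 2b$. For $i \leq 1$ it therefore remains to see that $\mc L_F = 0$ for each prime divisor $F$. If $e_F > 1$, then $\omega$ permutes the simple $A_F$-modules cyclically, none is self-dual and $\mc L_F = 0$. If $e_F = 1$, then $A_F$ and $B_F$ are semisimple modulo a uniformizer, and Lemma \ref{lem:vanish} applies. $\qquad \Box$
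\\[2mm]

By Section \ref{sec:homhom} this proves Theorem \ref{thmi:1}.a--c, for affine Hecke algebras and for Bernstein blocks.

The rank of $\mc L_S$ can be expressed without $B$. For each simple $A_S$-module with $\omega \otimes U \cong U$, fix such an isomorphism. The functor $\omega \otimes -$ then acts on the Ext groups between these modules, and we put
\[
\chi^\omega_S (U,U') = \sum\nolimits_i (-1)^i \tr \big( \omega \otimes - , \Ext^i_{A_S}(U,U') \big) .
\]
Other choices rescale the rows and columns of this matrix.

\begin{lem}\label{lem:rank}
The rank of $\mc L_S$ is the rank of the matrix $\chi^\omega_S$. For any $y \in S$, it depends only on the Morita class of the completion of $A$ at $y$, together with a branch of $S$ in the spectrum of the completed centre.
\end{lem}
\emph{Proof.}
Choose the isomorphisms so that each $U$ becomes a $B_S$-module, and let $U_\zeta$ be its twist by $\zeta$. The sums $\sum_\zeta \zeta^{\mp 1} U_\zeta$ are bases of the eigenspaces of $\mc R_S (B) \otimes \C$ for the two characters $\zeta \mapsto \zeta^{\pm 1}$. We have $\Ext_{B_S} = (\Ext_{A_S})^{\Z / N}$. So the Euler pairing between these eigenspaces has matrix $N \chi_S^\omega$, up to conjugation of its cyclotomic entries. This proves the first claim.

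The local ring of $X$ at $S$ maps flatly to the local ring of the completion at the branch, and its maximal ideal generates the maximal ideal there. Hence base change between the strict henselizations preserves the simple modules and their Ext groups. The functor $\omega \otimes -$ is the Nakayama functor relative to the canonical module of the centre, so it commutes with completion and with Morita equivalences. $\qquad \Box$

\subsection{Graded Hecke algebras}

Let $\mh H$ be a graded Hecke algebra with group $G$ and $n = \dim \mf t$. Dualizing \eqref{eq:koszul} shows that $\omega^{-1} = \Ext^n_{\mh H^e}(\mh H,\mh H^e)$ is the bimodule $\mh H$ twisted by $\sigma$; compare \cite{BGS}. So we can take
\[
N = 2, \qquad B = \mh H \rtimes \langle \sigma \rangle .
\]
Let $B^0 = \C [G] \rtimes \langle \sigma \rangle$, a semisimple subalgebra of $B$. We extend each self-dual irreducible $\mh H$-module $U$ to $B$ and put $\tau_U (h) = \tr (h \sigma,U)$. By \eqref{eq:koszul} the complex $\Hom_G (\Lambda^* \mf t^* \otimes U,U')$ computes $\Ext^*_{\mh H}(U,U')$, equivariantly for $\sigma$. For a point $x \in \mf t / G$ this gives
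\begin{equation}\label{eq:EP}
\chi_x^\omega (U,U') = |G|^{-1} \sum\nolimits_{g \in G} \det (1-g) \, \overline{\tau_U (g)} \, \tau_{U'}(g) .
\end{equation}

\begin{thm}\label{thm:dirac}
Let $x \in \mf t / G$. If $n$ is odd, then $\mc L_x (\mh H) = 0$. If $n$ is even, then $\mr{Sp}_x (\mh H)$ is spanned by the Dirac indices
\[
I(U)(g) = \tau_U (g) \tr (g \gamma,\mh S) \qquad (g \in \widetilde G)
\]
of the self-dual irreducible modules with central character $x$, and
\[
\dim \mc L_x (\mh H) = \dim \mr{Sp}_x (\mh H) .
\]
\end{thm}
\emph{Proof.}
Conjugation by $\sigma$ shows that $\tau_U (g) = 0$ if $\det (g) = -1$. Elliptic elements have determinant $(-1)^n$. So \eqref{eq:EP} vanishes for odd $n$. The case $n=0$ is trivial, and we assume from now on that $n \geq 2$ is even.

For any $B$-module $U$, the involution $\sigma \otimes \gamma$ of $U \otimes \mh S$ commutes with $\widetilde G$ and anticommutes with $\mc D$. Denote its eigenspaces by $(U \otimes \mh S)^\pm$. For finite dimensional $U$, the function $I(U)$ is the difference of their characters. It is zero if $U$ is induced from $\mh H$.

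Let $U$ be self-dual and irreducible with central character $x$. On each isotypic part of $U \otimes \mh S$ the operator $\mc D$ is either invertible or of square zero. By Theorem \ref{thm:BCT} and \eqref{eq:spin} it follows that $I(U) \in \mr{Sp}_x (\mh H)$. By \eqref{eq:spin} and \eqref{eq:EP}, $\chi^\omega_x$ is the Gram matrix of the functions $I(U)$. So it remains to show that they span.

Let $\psi = \sum_\rho a_\rho \chi_\rho \in \mr{Sp}_x (\mh H)$ be orthogonal to all of them. By Theorem \ref{thm:BCT}.b it is then orthogonal to $I(U)$ for every simple $B$-module $U$. We will prove that $\psi = 0$.

\emph{Step 1. A class on a quadric.}

Replace $k$ by $rk$, where $r$ is a central variable of degree one. This turns $B$ into a graded algebra $\mathbf B$, which has finite global dimension because $\mathbf B / r$ is a crossed product of $\mc O (\mf t)$ with $B^0$. Choose homogeneous generators $z_1 = \Omega, z_2, \dots, z_m$ of $\mc O (\mf t)^G$. Then $\mathbf B$ is a regular algebra over the affine space $E$ with coordinates $z_1,\dots,z_m,r$. The grading defines an action of $\C^\times$ that contracts $E$ to $0$. Put
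\[
h = z_1 - \Omega (x) r^2 , \quad Z = \{ h = 0 \}, \quad Z_0 = \{ h = r = 0 \} , \quad E_1 = \{ r = 1 \} .
\]
Let $P_\rho^\pm = \mathbf B \otimes_{B^0} (\rho \otimes \mh S^*)$, where $\sigma$ acts on $\rho \otimes \mh S^*$ by $\pm \gamma$. These projective modules represent the functors $U \mapsto \Hom_{\widetilde G}(\rho, (U \otimes \mh S)^\pm)$. If $x(\rho) = x$, the Dirac operator gives maps $P_\rho^+ \rightleftarrows P_\rho^-$ whose composites are multiplication by $h$. Let $\mc G_\rho$ be the cokernel of $P_\rho^- \to P_\rho^+$, and put
\[
\alpha = \sum\nolimits_\rho a_\rho [\mc G_\rho] \in G_0 (\mathbf B / h) \otimes \C .
\]
Its image in $G_0 (\mathbf B) \otimes \C$ is $\beta = \sum_\rho a_\rho ([P_\rho^+] - [P_\rho^-])$.

The map $P_\rho^- \to P_\rho^+$ remains injective modulo $r$, so $r$ is not a zero divisor on $\mc G_\rho$. Moreover $\mc G_\rho / r = \rho \otimes \mc S$, where $\mc S$ is the cokernel of Clifford multiplication on $\mc O (\mf t) \otimes \mh S^*$. Since $\psi$ is supported on elliptic elements, we can write $\psi (g) = \det (1-g) \psi' (g)$ with $\psi'$ a linear combination of spin characters. The derived restriction of $\alpha$ to $r = 0$ is therefore $\sum_j (-1)^j [\Lambda^j \mf t^* \otimes \psi' \otimes \mc S]$. The Koszul complex of $\mf t$ is exact away from the origin, so
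\begin{equation}\label{eq:zero}
\text{the derived restriction of } \alpha \text{ to } r=0 \text{ vanishes over } Z_0 \setminus \{0\} .
\end{equation}

\emph{Step 2. The regular locus.}

Let $E' \subset E \setminus \{0\}$ be the set of points at which $\mathbf B / h$ has finite global dimension. It is open, because the global dimension at $y$ is at most $l$ exactly when the $l$-th syzygy of the diagonal bimodule is projective at $(y,y)$. The cone $\Omega = 0$ in $\mf t$ is smooth away from $0$, and $r$ is not a zero divisor in $\mathbf B / h$. Hence $Z_0 \setminus \{0\} \subset E'$. The complement of $E'$ is thus a cone that meets $\{r=0\}$ only in $0$. It has dimension at most one and meets $E_1$ in a finite set.

By Theorem \ref{thm:dec} the complex $\mc M = \mc M (\mathbf B)$ is a sum of shifts of simple perverse sheaves $Q$. By Lemma \ref{lem:vanish}, if $Q$ is supported in $Z$ then its support is disjoint from $E'$, and hence meets $E_1$ in a finite set. The divisible group $\C^\times$ permutes the finitely many isomorphism classes of the $Q$, so it fixes each of them. In particular all complexes below are locally constant along the $\C^\times$-orbits.

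Let $i : Z \to E$ be the inclusion and put $\xi = \cl_Z (\alpha) \in H^* (Z, i^! \mc M)$. Over $E'$ the algebra $\mathbf B / h$ is regular, and restriction of scalars is a morphism $\mathbf B / h \to \mathbf B$ in $\mc K$. As $\mc M (\mathbf B / h)$ is supported on $Z \cap E'$, this gives a map $\mc M (\mathbf B / h) \to i^! \mc M$ there. By naturality it sends the class of $\alpha$ to $\xi$. Now \eqref{eq:zero} and Proposition \ref{prop:real}.c, applied to $\mathbf B / h$, show that
\begin{equation}\label{eq:zero2}
\xi \text{ restricts to zero in } H^* (Z_0 \setminus \{0\}, i^! \mc M) .
\end{equation}

\emph{Step 3. The Lefschetz argument.}

Let $Q$ be a simple perverse summand whose support is not contained in $Z$, and let $\xi_Q^l \in H^l (Z,i^! Q)$ be the components of $\xi$. The complex $i^! Q [1]$ is perverse. Restriction to the zero set of one function lowers perverse degrees by at most one, so $(i^! Q)|_{Z_0}$ lies in perverse degrees $\geq 0$. Its cohomology with support in $\{0\}$ therefore vanishes in negative degrees. Since $Z$ and $Z_0$ both contract to $0$, we obtain for $l < 0$
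\[
H^l (Z, i^! Q) \cong H^l (Z_0, i^! Q) \hookrightarrow H^l (Z_0 \setminus \{0\}, i^! Q) .
\]
By \eqref{eq:zero2}, $\xi^l_Q = 0$ for $l<0$.

On the other hand, the support of $Q$ is a cone, so it is not contained in $E_1$ and $Q|_{E_1}[-1]$ is perverse. Artin's vanishing theorem gives $H^l (E_1,Q) = 0$ for $l \geq 0$. Thus in every degree the image of $\xi_Q^l$ in $H^l (E_1,Q)$ is zero.

\emph{Step 4. Conclusion.}

The image of $\xi$ in $H^* (E_1,\mc M) \cong HP_* (B)$ is the Chern character of $\beta|_{r=1}$. By Steps 2 and 3 it lies in a summand of $\mc M |_{E_1}$ with finite support, so it is determined by its stalks. Its stalk at $y$ is the Chern character of $\beta$ in $HP_0 (B|_y)$. This is given by the numbers
\[
\sum\nolimits_\rho a_\rho \big( \dim \Hom (P_\rho^+,U) - \dim \Hom (P_\rho^-,U) \big) = \langle \psi, I(U) \rangle ,
\]
where $U$ runs through the simple $B|_y$-modules. They are zero by assumption. Hence the Chern character of $\beta|_{r=1}$ vanishes in $HP_0 (B)$.

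The algebra $B$ is filtered with lowest term $B^0$, and the Hochschild homology of its associated graded algebra vanishes in large degrees. Block's theorem \cite{Blo} says that under these conditions $HP_* (B^0) \to HP_* (B)$ is an isomorphism. So the virtual $B^0$-module from which $\beta$ is induced is zero. Its character at $g \sigma$ is $2 \psi (g) \tr (g \gamma,\mh S^*)$. By \eqref{eq:spin}, $\psi$ vanishes on the elliptic elements, and therefore $\psi = 0$. $\qquad \Box$
\\[2mm]

We work out two series, with $\Gamma = 1$ and $\mf t^*$ spanned by the roots.

\begin{prop}\label{prop:AB}
\enuma{
\item For type $A_{l-1}$ with $l \geq 2$ and $k \neq 0$, all $\mc L_x$ are zero.
\item Consider type $B_n$ with $n \geq 1$, with parameter $k \neq 0$ on the roots $\pm e_i \pm e_j$ and parameter $mk$ on the roots $\pm e_i$. Then $\bigoplus_x \mc L_x$ has dimension one if
\[
n = 2ab \quad \text{and} \quad m = a - b
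\]
for some positive integers $a,b$. Otherwise it is zero.
}
\end{prop}
\emph{Proof.}
(a) The elliptic elements are the $l$-cycles. By \eqref{eq:EP} we must show that $\tau = \tau_U$ vanishes on them. We have $\tau (g w g^{-1}) = \det (g) \tau (w)$, which settles the case of even $l$.

For odd $l$ let $w$ be the cycle $(3\,4 \cdots l)$, an even permutation. Let $v_i \in \mf t^*$ be the images of the standard basis vectors. A direct calculation gives
\[
[\tilde v_1, \tilde v_2] = \pm \tfrac{k^2}{4} \sum\nolimits_{j=3}^l \big( (1\,2\,j) - (2\,1\,j) \big) .
\]
Since $\tilde v_1$ commutes with $w \sigma$, the element $[\tilde v_1,\tilde v_2] w \sigma$ is a commutator and $\tau ([\tilde v_1,\tilde v_2] w) = 0$. The $l$-cycles $(1\,2\,j) w$ are conjugate to each other under powers of $w$, and conjugate to the $(2\,1\,j) w$ under $(1\,2)$. Hence $2(l-2) \tau ((1\,2\,3) w) = 0$.

(b) By Theorem \ref{thm:dirac} we may assume that $n$ is even, and we must determine the spaces $\mr{Sp}_x$. Identify a partition $\lambda$ of $n$ with the corresponding representation of $S_n$, inflated to $W$. The lifts of the sign changes generate the Clifford algebra. Hence the spin representations $\lambda \otimes \mh S$ are irreducible and distinct, and by counting dimensions there are no others.

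The representation $\lambda$ extends to $\mh H$, with $e_i$ acting as $k(m + J_i)$, where $J_i$ is the $i$-th Jucys--Murphy element. As $-1 \in W$ acts trivially, all $\tilde v$ act as zero and $\mc D = 0$. By Theorem \ref{thm:BCT}.b the coordinates of $x(\lambda \otimes \mh S)$ are the numbers $k(m+c)$, where $c$ runs through the contents of the boxes of $\lambda$.

By \eqref{eq:spin}, $\tr (g,\mh S) \neq 0$ exactly when the positive cycles of $g$ have odd length and the negative cycles have even length. An element is elliptic when it has no positive cycles. Thus for a class function $\phi$ of $S_n$, the product $\phi \chi_{\mh S}$ is supported on elliptic elements if and only if the symmetric function of $\phi$ is a polynomial in the even power sums. Such polynomials have the plethysms $s_\nu [p_2]$ as a basis. Littlewood's formula \cite{Lit} reads
\[
s_\nu [p_2] = \sum\nolimits_{\kappa,\eta} \pm c^\nu_{\kappa \eta} \, s_{\lambda (\kappa,\eta)} ,
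\]
where $\lambda (\kappa,\eta)$ has empty 2-core and 2-quotient $(\kappa,\eta)$. A box of $\kappa$ with content $c$ contributes the contents $2c, 2c+1$ to $\lambda (\kappa,\eta)$, and a box of $\eta$ contributes $2c,2c-1$.

Put $F_\kappa = \sum_c y^{m+2c}$, a formal sum over the contents of $\kappa$, and let a bar denote $y \mapsto y^{-1}$. The central character of $\lambda (\kappa,\eta) \otimes \mh S$ is encoded by
\begin{equation}\label{eq:F}
(1+y) F + (1+y^{-1}) \overline F , \qquad F = F_\kappa + \overline{F_\eta} .
\end{equation}
Suppose that $\phi = \sum_\nu b_\nu s_\nu [p_2]$ involves only one central character, and that $b_\nu \neq 0$. Both $\lambda (\nu,\emptyset)$ and $\lambda (\emptyset,\nu)$ occur in $\phi$, with coefficient $\pm b_\nu$. Comparing \eqref{eq:F} for these two gives $F_\nu = \overline{F_\nu}$, so $m \in \Z$. All exponents in $F$ then have the same parity, and \eqref{eq:F} determines $F$. A partition is determined by its contents, so $\phi$ is a multiple of a single $s_\nu [p_2]$.

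Take for $\eta$ a single box and for $\kappa$ the result of removing from $\nu$ a corner of content $c$. The equality $F = F_\nu$ gives $c = -m$. So $\nu$ has only one corner: it is a rectangle with $a$ rows and $b$ columns, where $a-b=m$ and $2ab = n$. These equations have at most one solution.

Conversely, for this rectangle $c^\nu_{\kappa \eta} \neq 0$ only if $\eta$ is the complement of $\kappa$, rotated by a half turn. The rotation sends the content $c$ to $-m-c$. Hence $F = F_\nu$ for all terms of $s_\nu [p_2]$. $\qquad \Box$

\subsection{Affine Hecke algebras}

We return to $\mc H = \mc H (\mc R,q)$ and $X = T/W$.

\begin{thm}\label{thm:supports}
\enuma{
\item If $\mc L_S (\mc H) \neq 0$, then $S$ is the image of a coset $u \exp (x) T^P$, where $u \in T_P$ is unitary and $x \in \mr{Lie}(T_P)$ is real.
\item For $S$ of this form, let $\mh H_{P,u}$ be the graded Hecke algebra that Theorem \ref{thm:red}.b attaches to $\mc H_P$ and $u$. The rank of $\mc L_S (\mc H)$ is $\dim \mr{Sp}_x (\mh H_{P,u})$ if $|P|$ is even, and zero if $|P|$ is odd.
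}
\end{thm}
\emph{Proof.}
Let $S \subset X$ be closed and irreducible, and let $S' \subset T$ be an irreducible component of its preimage. The roots that are constant on $S'$ form a parabolic subsystem. After moving $S'$ by $W$ we may assume that it is $R_P$. Then $S'$ lies in one coset of $T^P$.

Take a very general point $t \in S'$. For $\alpha \notin R_P$ the value $\alpha (t)$ avoids any given countable set. The group $W_t$ fixes $S'$ pointwise, so it fixes a tangent vector on which no root outside $R_P$ vanishes. The stabilizer of a vector is generated by reflections, so $W_t \subset W(R_P)$. Thus Theorem \ref{thm:red}.a applies. By Lemma \ref{lem:rank}, $\mc L_S (\mc H)$ has the same rank as $\mc L_{S''}(\mc H^P)$, where $S''$ is the image of $S'$ in $T / W(R_P)$.

The connected group $T^P$ acts on $\mc H^P$ and permutes the finitely many subvarieties for which this rank is nonzero. So it stabilizes each of them. If the rank is nonzero, $S'$ is therefore a full coset of $T^P$, which proves (a).

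For $S' = t_0 T^P$ with $t_0 = u \exp (x) \in T_P$, pass to the \'etale cover $\mc H_P \otimes \mc O (T^P)$ of $\mc H^P$. By Lemma \ref{lem:rank} the rank is $\dim \mc L_{t_0}(\mc H_P)$, and by Theorem \ref{thm:red}.b this equals $\dim \mc L_x (\mh H_{P,u})$. Now apply Theorem \ref{thm:dirac}. $\qquad \Box$

\begin{prop}\label{prop:mu}
In \eqref{eq:tors} one can take $N = 2$ and $z = \mu / \delta^2$. Then $\mc L_X$ is the local system defined by $\sqrt \mu / \delta$.
\end{prop}
\emph{Proof.}
Let $dt$ be a translation invariant $n$-form on $T$. The form $\delta \, dt$ is $W$-invariant, and we take for $K_X$ its divisor on $X$. With $\pi : T \to X$ the quotient map, we must show that
\begin{equation}\label{eq:div}
\pi^* (K_X + D) - \mr{div}(\delta) = - \tfrac12 \mr{div}(\mu) .
\end{equation}
Let $F' \subset T$ be a prime divisor with image $F$. At most one pair of roots $\pm \alpha$ is constant on $F'$. As in the previous proof, the completion of $\mc H$ at a very general point of $F$ is Morita equivalent to that of some $\mc H^P$ with $|P| \leq 1$. Hence $e_F \leq 2$, and $e_F = 1$ exactly when the principal series is irreducible at that point.

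By \eqref{eq:c} and the positivity of $q$, the zeros of $c_\alpha$ are simple, are not zeros of $c_{-\alpha}$ and do not lie in $T^{s_\alpha}$. The poles of $c_\alpha$ are simple and coincide with those of $c_{-\alpha}$. Kato's criterion gives the following table, whose last column is the coefficient of $F'$ on the left hand side of \eqref{eq:div}.
\[
\begin{array}{l|c|c|c|c}
F' & \text{ramification of } \pi & e_F & \mr{ord}_{F'} \mu & \text{coefficient} \\ \hline
\text{zero of some } c_\alpha & 1 & 2 & -1 & 1/2 \\
\text{pole of some } c_\alpha & 2 & 1 & 2 & -1 \\
\text{in } T^{s_\alpha}, \text{ not a pole} & 2 & 2 & 0 & 0 \\
\text{any other} & 1 & 1 & 0 & 0
\end{array}
\]
This proves \eqref{eq:div}. $\qquad \Box$

\begin{cor}\label{cor:classical}
\enuma{
\item Let $\mc H$ be a tensor product of affine Hecke algebras of general linear groups, with positive parameters different from 1. Then $\mc L_S = 0$ for all $S \neq X$. This applies to every Bernstein block of $GL_d$ over a non-archimedean local field.
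\item Let $\mc H$ be the Hecke algebra of the Coxeter group of type $\widetilde C_n$, $n \geq 2$. Let $q_0,q_n$ be the parameters of the two end nodes and $q \neq 1$ that of the other nodes, and put $m_\pm = \log (q_n q_0^{\pm 1}) / (2 \log q)$. The $S$ with $\mc L_S \neq 0$ correspond bijectively to the pairs of partitions $(\nu_+,\nu_-)$ with $2 |\nu_+| + 2 |\nu_-| \leq n$, such that $\nu_\pm$ is empty or an $a \times b$ rectangle with $a - b = m_\pm$. The variety $S$ has codimension $2 |\nu_+| + 2 |\nu_-|$ and $\mc L_S$ has rank one.
}
\end{cor}
\emph{Proof.}
In both cases $W$ acts on $T = (\C^\times)^n$ by permuting, and in (b) also inverting, the coordinates. So the stabilizers $W(R_P)_u$ are reflection groups. If such a group has no elliptic elements on $\mr{Lie}(T_P)$, it does not contribute to Theorem \ref{thm:supports}. Otherwise $\mh H_{P,u}$ is a tensor product of algebras as in Proposition \ref{prop:AB}. By the K\"unneth formula the matrices $\chi^\omega_x$ are multiplicative in tensor products. Hence no factor of type $A$ can occur.

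In (a) this leaves only $P = \emptyset$. The blocks of $GL_d$ are of this form by \cite{BuKu}.

In (b) it leaves the case where $R_P$ has type $B_l$ and $u \in \{ \pm 1 \}^l$. Then $\mh H_{P,u}$ has type $B_{l_+} \times B_{l_-}$ with $l_+ + l_- = l$. By Theorem \ref{thm:red}.b the parameter ratios of the two factors are $m_+$ and $m_-$. Apply Proposition \ref{prop:AB}.b. $\qquad \Box$
\\[2mm]

For $GL_n$ take $\delta = \prod_{i<j} (t_i - t_j)$. Then $\mu / \delta^2$ is a constant multiple of $\prod_{i \neq j}(t_i - q t_j)^{-1}$. So Theorem \ref{thmi:3} follows from Theorem \ref{thm:main}, Proposition \ref{prop:mu} and Corollary \ref{cor:classical}.a.

\end{document}
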